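\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{mathrsfs}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A Cobham theorem for rational maps]{Criteria for algebraic independence and a Cobham theorem for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ and $S$ be rational maps of degree at least 2 having an attracting fixed point at $0$. We prove that a transcendental solution of a linear functional equation in $f,f\circ R,f\circ R^{2},\dots$ and a transcendental solution of such an equation for $S$ are algebraically independent, unless $R^{a}\circ S^{b}=R^{2a}$ for some $a,b\ge1$. The exception is necessary, and the maps need not commute. The case $R=z^{p}$, $S=z^{q}$ is the conjecture of Loxton and van der Poorten. We also prove a version for any number of maps and arbitrary algebraic arguments. The last section treats the case in which one of the two fixed points is repelling.
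\end{abstract}

\maketitle

\section*{Introduction}

Let $R\in\C(z)$ be a rational map of degree at least 2 and $o$ an attracting fixed point of $R$; the multiplier may vanish. We write $R^{n}$ for the iterates of $R$ and $\Omega$ for the immediate basin of $o$. A meromorphic germ $f$ at $o$ is an \emph{$R$-Mahler function} if it is an entry of a column vector $F$ of such germs satisfying
\begin{equation}
F(z)=A(z)F(R(z)),\qquad A\in GL_{N}(\C(z)).\label{eq:system}
\end{equation}
This happens whenever $a_{0}f+a_{1}f\circ R+\dots+a_{n}f\circ R^{n}=0$ with rational $a_{i}$ and $a_{0}\ne0$. Equation (\ref{eq:system}) continues $f$ meromorphically to $\Omega$. The $R$-Mahler functions form a $\C(z)$-algebra $\M_{R}$, which is closed under differentiation. For $R=z^{p}$ they are the classical Mahler functions, among them the generating series of $p$-automatic sequences.

Two different maps can share transcendental Mahler functions. Suppose that $R$ and $S$ both have an attracting fixed point at $0$ and that $R^{a}\circ S^{b}=R^{2a}$. If $r$ is rational and $r(0)=0$ then
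\begin{equation}
f=\sum_{n=1}^{\infty}r\circ R^{an}\qquad\text{satisfies}\qquad f\circ R^{a}=f\circ S^{b}=f-r\circ R^{a}.\label{eq:example}
\end{equation}
Our main theorem says that there is no other source of dependence. Let $K$ be the field of algebraic functions, realized as Puiseux series at $0$.

\begin{thm}
\label{thm:pair}Let $R$ and $S$ be rational maps of degree at least 2 having an attracting fixed point at $0$. The following are equivalent.
\begin{enumerate}
\item[(i)] There are no integers $a,b\ge1$ with $R^{a}\circ S^{b}=R^{2a}$.
\item[(ii)] Every function which is both $R$-Mahler and $S$-Mahler is algebraic.
\item[(iii)] Any transcendental $f\in\M_{R}$ and $g\in\M_{S}$ are algebraically independent over $\C(z)$.
\item[(iv)] The algebras $K\M_{R}$ and $K\M_{S}$ are linearly disjoint over $K$.
\end{enumerate}
\end{thm}

For example, the generating series of complete $\{2,3\}$-trees satisfies $f(z)=z+f(z^{2}+z^{3})$ and is transcendental \cite{DFM}. It is algebraically independent of every transcendental Mahler function, in any base $p$. Indeed, a failure of (i) would give $p^{b}=3^{a}$ by comparing degrees and $p^{b}=2^{a}$ by comparing orders at $0$.

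\bigskip{}

The second theorem allows any number of maps, and algebraic changes of variable. Call $R$ and $S$ \emph{intertwined} if, for some $a,b\ge1$, the map $(R^{a},S^{b})$ leaves invariant an irreducible curve in $\PP^{1}\times\PP^{1}$ on which both projections are non-constant. This forces $(\deg R)^{a}=(\deg S)^{b}$.

\begin{thm}
\label{thm:many}Let $R_{1},\dots,R_{s}$ be rational maps of degree at least 2, no two of them intertwined, with immediate attracting basins $\Omega_{1},\dots,\Omega_{s}$. Let $f_{i}$ be a transcendental $R_{i}$-Mahler function on $\Omega_{i}$, and $g_{i}$ a germ at $t_{0}$ of a non-constant algebraic function with $g_{i}(t_{0})\in\Omega_{i}$. Then $f_{1}\circ g_{1},\dots,f_{s}\circ g_{s}$ are algebraically independent over $\C(t)$.
\end{thm}

Both theorems are deduced in the second section from Theorem \ref{thm:main}, whose proof occupies the first. The idea is to regard a relation as living on a curve in $(\PP^{1})^{s}$, and to magnify the curve near a point where it leaves the product of the basins. The functional equations carry the relation to the magnified curves. We show that curves carrying a relation cannot accumulate, because a deformation would move the boundary of one basin away from the others. The magnified curves therefore repeat, and this yields an invariant algebraic curve.

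\bigskip{}

The background is Cobham's theorem on automatic sequences and its strengthening conjectured by Loxton and van der Poorten. For $R=z^{p}$ and $S=z^{q}$, with $p$ and $q$ multiplicatively independent, (ii) was proved by Adamczewski and Bell \cite{AB} and again by Sch\"afke and Singer \cite{SS}, and (iii) by Adamczewski, Dreyfus, Hardouin and Wibmer \cite{ADHW}. Adamczewski and Faverjon treated any number of bases and linear disjointness, for series with algebraic coefficients \cite{AF1,AF2}. The papers \cite{SS,ADHW} also cover pairs of shifts and pairs of dilations, and de Shalit found elliptic analogues, starting from a criterion for periodicity \cite{dS1,dS2,dS3}. All these results concern commuting endomorphisms of a one-dimensional algebraic group, and \cite{ADHW} asks for a general principle behind them. When $R$ and $S$ do not commute there is no consistency equation between the two systems to start from. The proof below uses neither such an equation nor Galois theory, and it is also a new proof for $z^{p}$ and $z^{q}$.

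For one general map, equations of order one were studied by Di Vizio, Fernandes and Mishna \cite{DFM}. Relations among the conjugacies of B\"ottcher and Poincar\'e were studied in \cite{Ng,Pa,Sa}. Several of our tools come from complex dynamics. Identities like the one in (i), and the use of normal families of local symmetries, go back to Levin and to Levin and Przytycki \cite{LP}; see also \cite{DFG,JX}. Lemma \ref{lem:zoom} adapts standard Pesin theory \cite{PU}. Lemma \ref{lem:alg} is a variant of results of Eremenko, of Buff and Epstein \cite{BE} and of Inou \cite{In}. The case $s=1$ of Theorem \ref{thm:main}, which is a step in the proof, is for $z^{p}$ a form of Rand\'e's natural boundary theorem \cite{BCR}. We use freely the basic facts on iteration \cite{Mi}, potential theory \cite{Ra} and planar Brownian motion \cite{MP}.

In the third section we allow one of the two fixed points to be repelling. The case where both are repelling, which contains de Shalit's elliptic setting, is not settled here.

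\section{The theorem on linear independence}

\subsection{The statement and some reductions}

For $1\le i\le s$ let $R_{i}$ be a rational map of degree at least 2 with an immediate attracting basin $\Omega_{i}$. Let $F_{i}$ be a column vector of $R_{i}$-Mahler functions which are linearly independent over the algebraic functions. Put
\[
\Phi(x_{1},\dots,x_{s})=F_{1}(x_{1})\otimes\dots\otimes F_{s}(x_{s}),\qquad R^{\bn}=(R_{1}^{n_{1}},\dots,R_{s}^{n_{s}}).
\]
A \emph{configuration} $(Y,u,g)$ consists of a connected Riemann surface $Y$, a point $u\in Y$, and a holomorphic map $g=(g_{1},\dots,g_{s}):Y\to(\PP^{1})^{s}$ such that $g_{i}(u)\in\Omega_{i}$ and $g_{i}(Y)\not\subset\Omega_{i}$ for every $i$. A \emph{relation} on it is a non-zero row vector $c$ of meromorphic functions on $Y$ with $c\cdot\Phi(g)=0$ near $u$. This identity then holds on the component $V$ of $\bigcap g_{i}^{-1}(\Omega_{i})$ which contains $u$.

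\begin{thm}
\label{thm:main}Suppose that a configuration $(Y,u,g)$ carries a relation. Then $s\ge2$ and two of the $R_{i}$ are intertwined. If $s=2$ then $g(Y)$ lies in an algebraic curve which is preperiodic under $(R_{1}^{a},R_{2}^{b})$ for some $a,b\ge1$.
\end{thm}

We first reduce to the case where each $F_{i}$ itself satisfies (\ref{eq:system}), with a matrix $A_{i}$. Drop the index. The entries of $F$ occur in a solution $\widetilde{F}$ of such a system. Let $E$ be the field generated over $\C(z)$ by the entries of $\widetilde{F}$, and $L$ the algebraic closure of $\C(z)$ in $E$. Then $L$ is finite over $\C(z)$ and stable under composition with $R$. So $L=\C(X)$ for a compact Riemann surface $X$, with maps $\pi:X\to\PP^{1}$ and $\widetilde{R}:X\to X$ satisfying $\pi\widetilde{R}=R\pi$. The elements of $L$ are meromorphic on $\Omega$, so $\pi$ has a holomorphic section over $\Omega$ which commutes with the dynamics. Hence $\widetilde{R}$ has an attracting fixed point, whose immediate basin is mapped isomorphically onto $\Omega$. As $\deg\widetilde{R}\ge2$, it follows that $X\simeq\PP^{1}$.

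Extend $F$ to a basis of the $L$-span of the entries of $\widetilde{F}$. The composite of this basis with $R$ spans the same space, so the basis satisfies an invertible system over $L$. It is linearly independent over the algebraic functions, because $E/L$ is a regular extension. Now replace $R$ by $\widetilde{R}$, and $Y$ by the component of the normalization of $Y\times_{\PP^{1}}X$ singled out by the section. Invariant and preperiodic curves descend under $\pi$, so nothing is lost.

Next, we move the attracting fixed points to $\infty$, so that each $\partial\Omega_{i}$ is a compact subset of $\C$. Finally, passing to a subfamily of the pairs $(R_{i},F_{i})$, we assume for the rest of this section:
\begin{equation}
\text{no proper subfamily has a configuration carrying a relation.}\tag{M}\label{eq:M}
\end{equation}
It is enough to prove that then $s\ge2$, and that every configuration carrying a relation lies in an algebraic curve preperiodic under some $R^{\bn}$ with all $n_{i}\ge1$.

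\begin{lem}
\label{lem:aligned}If $(Y,u,g)$ carries a relation then $V$ is a component of $g_{i}^{-1}(\Omega_{i})$ for every $i$.
\end{lem}

\begin{proof}
Let $p\in\partial V$ and $I=\{i\,|\,g_{i}(p)\notin\Omega_{i}\}\ne\emptyset$. We have to show that $I$ contains every index. If not, contract the relation $c$ with $\bigotimes_{i\notin I}F_{i}(g_{i})$. The result $c'$ is meromorphic on the union of $V$ and a disc around $p$. If $c'\ne0$, it is a relation on that disc for the subfamily $I$. If $c'=0$, a non-zero slice of $c$, obtained by fixing the tensor indices that belong to $I$, is a relation on $Y$ for the complementary subfamily. Both cases contradict (\ref{eq:M}).
\end{proof}

\subsection{A lemma on one map}

In this subsection we drop the index $i$. Let $\Sigma\subset\C$ be a finite set containing the finite critical points of $R$ and the finite poles of $R$, $A$ and $A^{-1}$. Put $d(z)=\min(1,\dist(z,\Sigma))$. The set $\partial\Omega$ is not polar. Let $G$ be the Green function of $\Omega$ with pole at $\infty$, and $\omega$ the harmonic measure seen from $\infty$. The logarithmic potential of $\omega$ is bounded below, so $\log d$ and $\log|R'|$ are $\omega$-integrable.

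The map $R$ sends Brownian motion in $\Omega$, started at $z$ and stopped on $\partial\Omega$, to the same process started at $R(z)$, up to a change of time. Call an event \emph{terminal} if it depends only on the germ of the unparametrized path at its endpoint. The probability of a terminal event is a harmonic function of the starting point. Hence the null terminal events do not depend on the starting point. If a terminal event is $R$-invariant, its probability is constant because $R^{n}(z)\to\infty$, and so is 0 or 1 by L\'evy's zero-one law. Thus $\omega$ is invariant and ergodic, and the Birkhoff averages of an integrable terminal function converge almost surely to its mean for paths started at $\infty$. Put $\chi=\int\log|R'|\,d\omega$.

\begin{lem}
\label{lem:zoom}The function $G$ tends to $0$ on $\partial\Omega$, and $\chi>0$. Given $\varepsilon>0$, there is a $\kappa>0$ with the following property. For almost every path $\gamma$, with endpoint $x$, and every $r_{0}>0$, there is a non-decreasing sequence of integers $n(m)\sim m\log2/\chi$ such that for all $m$ in a set of lower density at least $1-\varepsilon$, writing $r=2^{-m}r_{0}$ and $n=n(m)$:
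\begin{enumerate}
\item $2\kappa\le r|(R^{n})'(x)|\le1$, and $|(R^{n})'(z)/(R^{n})'(x)-1|\le1/50$ on $B(x,8r)$;
\item $|R^{j}(z)-R^{j}(x)|\le d(R^{j}(x))/2$ for $z\in B(x,8r)$ and $0\le j<n$;
\item the component of $\Omega\cap B(x,r/9)$ containing the end of $\gamma$ contains a disc of radius $2\kappa r$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $R:\Omega\to\Omega$ has degree at least 2, since $\Omega$ contains a critical point. So $G\circ R\ge G+G(\cdot,a)$ for some $a\in\Omega$. By Harnack's inequality in the variable $a$, we get $G\circ R\ge(1+\eta)G$ near $\partial\Omega$, for some $\eta>0$. Hence $G(z)\le C(1+\eta)^{-n}$ if the first $n$ iterates of $z\in\Omega$ stay near $\partial\Omega$. In particular $G\to0$ on $\partial\Omega$. Extended by zero, $G$ is subharmonic on $\C$, with Riesz measure proportional to $\omega$.

Suppose that $\chi\le0$. Given $\theta>0$, choose a small $\delta$ such that $\int\log\sup_{B(x,\delta)}|R'|\,d\omega(x)<\theta$. By the ergodic theorem, for almost every $x$ and all large $n$, the first $n$ iterates of $B(x,e^{-2\theta n})$ stay within $\delta$ of those of $x$. So $G\le C(1+\eta)^{-n}$ on this disc, and Jensen's formula gives $\omega(B(x,e^{-2\theta n}/2))\le C'(1+\eta)^{-n}$. For small $\theta$ this implies $\omega(B(x,r))\le r^{3}$ for almost every $x$ and all small $r$. This is impossible for a non-zero measure in the plane, so $\chi>0$.

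Write $x_{j}=R^{j}(x)$, $\lambda_{j}=|(R^{j})'(x)|$ and
\[
\Xi_{n}=\sum_{j<n}\frac{\lambda_{j}}{\lambda_{n}d(x_{j})}.
\]
On the natural extension of $(R,\omega)$, the series $\sum_{k\ge1}\bigl(|(R^{k})'(x_{-k})|\,d(x_{-k})\bigr)^{-1}$ converges almost surely, since $\chi>0$ and $\log d$ is integrable. Its value at the $n$-th iterate of a lift of $x$ dominates $\Xi_{n}$. So given $\varepsilon'>0$ there is a constant $b$ such that, almost surely, the $n$ with $\Xi_{n}>b$ have upper density less than $\varepsilon'$.

On $B(x_{j},d(x_{j})/2)$ we have $|R''/R'|\le C/d(x_{j})$, with $C\ge1$ independent of $x$ and $j$. Choose $0<\rho\le1$ with $9C\rho b\le1/100$. Suppose that $r\lambda_{n}\le\rho$ and $\Xi_{n}\le b$. Induction on $j\le n$ shows that on $B(x,8r)$
\[
\left|\log\frac{(R^{j})'(z)}{(R^{j})'(x)}\right|\le\sum_{k<j}\frac{9Cr\lambda_{k}}{d(x_{k})}\le\frac{1}{100},\qquad|R^{j}(z)-x_{j}|\le9r\lambda_{j}.
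\]
This gives (2) and the distortion bound in (1). In particular $R^{n}$ is univalent on $B(x,8r)$.

Let $\Lambda=\max_{\partial\Omega}|R'|$. For $\delta$ small, with probability greater than $1-\varepsilon'$ the component of $\Omega\cap B(x,\rho/10\Lambda)$ containing the end of $\gamma$ contains a disc of radius $\delta$. Call $n$ \emph{bad} if this fails for $R^{n}\circ\gamma$ or if $\Xi_{n}>b$. Almost surely the bad $n$ have upper density less than $2\varepsilon'$.

For large $m$ let $n(m)$ be the largest $n$ such that $r\lambda_{j}\le\rho$ for all $j\le n$. Then $\rho/\Lambda<r\lambda_{n(m)}\le\rho$. Hence $n(m)\sim m\log2/\chi$, and each value is taken at most $1+\log_{2}\Lambda$ times. If $\varepsilon'$ was chosen small enough, the $m$ with $n(m)$ bad have upper density at most $\varepsilon$. For the other $m$, the image $R^{n}(B(x,r/9))$ contains $B(x_{n},\rho/10\Lambda)$. Pull back the component that contains the end of $R^{n}\circ\gamma$. We get a connected subset of the full basin which contains the end of $\gamma$, and so lies in $\Omega$. It contains a disc of radius $\delta r/2\rho$. This proves the lemma, with $2\kappa=\min(\rho/\Lambda,\delta/2\rho)$.
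\end{proof}

\subsection{Magnifying a relation}

Apply Lemma \ref{lem:zoom} to each $R_{i}$ with $\varepsilon=1/4s$, and let $\kappa$ be the smallest of the resulting constants. Write $D_{t}=\{|w|<t\}$ and $D=D_{1/2}$. Let $\KK$ be the set of pairs $(h,u)$, with $h:D_{4}\to\C^{s}$ holomorphic and $B(u,\kappa)\subset D_{1/8}$, such that for every $i$
\[
h_{i}(0)\in\partial\Omega_{i},\qquad\kappa\le|h_{i}'(0)|\le1,\qquad|h_{i}'/h_{i}'(0)-1|\le1/10,\qquad h_{i}(B(u,\kappa))\subset\Omega_{i}.
\]
By the theorems of Montel and Hurwitz, $\KK$ is compact for locally uniform convergence. Each of its members defines a configuration on $D$ and on $D_{1}$.

Call a configuration \emph{local} if $Y$ is a disc and the $g_{i}$ are univalent with finite values. Consider any configuration carrying a relation. The set $\partial V$ is not polar in any disc that it meets. Otherwise, by Lemmas \ref{lem:aligned} and \ref{lem:zoom}, the Green function of $\Omega_{1}$ composed with $g_{1}$ would extend harmonically across a point of $\partial V$ and attain its minimum there. So we may always pass to a local configuration with a holomorphic relation, on a small disc centered at a suitable point of $\partial V$.

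Let $(Y,u,g)$ be such a local configuration. With positive probability, Brownian motion started at $u$ leaves $V$ at a point $x\in Y$. By Lemma \ref{lem:aligned}, its image under $g_{i}$ is then a Brownian path in $\Omega_{i}$ run until it hits $\partial\Omega_{i}$. Call $x$ \emph{typical} if it is the endpoint of a path whose $s$ images satisfy Lemma \ref{lem:zoom}, and the ergodic theorem for the functions $\log d_{i}$. Since polar sets are almost surely not hit, there are typical points outside any given polar set.

Fix a typical $x$ and such a path. Use Lemma \ref{lem:zoom} for $R_{i}$ with $r_{0}=|g_{i}'(x)|$, obtaining $\bn(m)=(n_{1}(m),\dots,n_{s}(m))$. Call a large $m$ \emph{good} if (1)--(3) hold for every $i$. The good $m$ have lower density at least $3/4$. For good $m$ put
\[
g^{[m]}(w)=R^{\bn(m)}\bigl(g(x+2^{-m}w)\bigr),\qquad P_{m}=\prod_{i}B\bigl(g_{i}(x),8|g_{i}'(x)|2^{-m}\bigr);
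\]
the second definition is used for all $m$. By (3), applied to $i=1$, there is a disc $B(u_{m},\kappa)\subset D_{1/8}$ with $x+2^{-m}B(u_{m},\kappa)\subset V$. Together with (1) this gives $(g^{[m]},u_{m})\in\KK$.

Let $U_{i}$ be square rational matrices such that $U_{i}^{\pm1}$ is holomorphic on $\C\smallsetminus\Sigma_{i}$. By a \emph{cocycle} we mean the sequence
\[
M_{m}(x_{1},\dots,x_{s})=\bigotimes_{i}U_{i}(x_{i})U_{i}(R_{i}x_{i})\cdots U_{i}(R_{i}^{n_{i}(m)-1}x_{i}),
\]
or one of its exterior powers. The \emph{basic cocycle} is the one with $U_{i}=A_{i}$. It satisfies
\begin{equation}
\Phi=M_{m}\cdot(\Phi\circ R^{\bn(m)}).\label{eq:transport}
\end{equation}
For any cocycle let $H_{m}=\prod_{i}\prod_{j<n_{i}(m)}\bigl(2/d_{i}(R_{i}^{j}g_{i}(x))\bigr)^{C}$, with $C$ large. By (2) and the ergodic theorem, for large good $m\le m'$ we have on $P_{m'}$
\begin{equation}
\|M_{m}^{\pm1}\|\le H_{m},\qquad\|M_{m}^{-1}M_{m'}\|\le H_{m'}/H_{m},\qquad H_{m}\le e^{C_{1}m}.\label{eq:cocycle}
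\end{equation}
The constant $C_{1}$ depends on the maps and the matrices, but not on the configuration or on $x$.

The next lemma prevents a magnified relation from tending to zero. We allow an extra variable $\tau$. Fix $q\ge1$ and put $\Delta_{m}=\{|z-x|\le2^{-m},\ |\tau|^{q}\le2^{-m}\}$. Let $\|v\|_{m}$ be the root mean square of $|v|$ on the distinguished boundary of $\Delta_{m}$. For holomorphic $v$ it is non-increasing in $m$ and at least $|v(x,0)|$.

\begin{lem}
\label{lem:doubling}Fix finitely many cocycles, and let $T$ be large. For each cocycle $M$ let $v$ be a holomorphic row vector on $\Delta_{T}$ with $v(x,0)\ne0$, and $\xi:\Delta_{T}\to\C^{s}$ a holomorphic map with $\xi(\Delta_{m})\subset P_{m}$ for $T\le m\le3T$. Then there is a good $m\in[T,2T)$ for which each of the vectors $v^{[m]}=v\cdot M_{m}(\xi)$ satisfies
\[
\log\frac{\|v^{[m]}\|_{m}}{\|v^{[m]}\|_{m+1}}\le C_{2}+\frac{3}{T}\sum_{v}\log\frac{\sup_{\Delta_{T}}|v|}{|v(x,0)|}.
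\]
Here $C_{2}$ depends only on the maps and the matrices, and the threshold for $T$ does not depend on the $v$ and $\xi$.
\end{lem}

\begin{proof}
For large $T$ there are at least $T/3$ good integers in $[T,2T)$, and at least one in $[2T,3T]$. Put $\mu_{m}=\log(\|v^{[m]}\|_{m}/H_{m})$. If $m<m'$ are consecutive good integers in $[T,3T]$, then (\ref{eq:cocycle}) gives $\|v^{[m']}\|_{m'}\le(H_{m'}/H_{m})\|v^{[m]}\|_{m+1}$. So the left hand side in the lemma, which is non-negative, is at most $\mu_{m}-\mu_{m'}$. Also by (\ref{eq:cocycle}),
\[
\log|v(x,0)|-6C_{1}T\le\mu_{m}\le\log\sup_{\Delta_{T}}|v|.
\]
Sum over the good $m\in[T,2T)$ and over the vectors $v$, and choose the $m$ with the smallest contribution.
\end{proof}

Let $\mathcal{B}_{\beta}$ be the set of holomorphic row vectors on the unit disc, or bidisc, whose root mean square is at most 1 at every radius less than 1, and at least $\beta$ at radius $1/2$. For $\beta>0$ it is compact and does not contain $0$. Fix $\beta_{0}=e^{-C_{2}-1}$, where $C_{2}$ is the constant for the basic cocycle. Let $\mathcal{X}\subset\KK$ be the compact set of pairs which carry, on $D_{1}$, a relation in $\mathcal{B}_{\beta_{0}}$. If $c$ is a holomorphic relation with $c(x)\ne0$, then (\ref{eq:transport}) and Lemma \ref{lem:doubling}, with $v=c$, $\xi=g$ and $T\to\infty$, show that
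\begin{equation}
(g^{[m]},u_{m})\in\mathcal{X}\quad\text{for infinitely many good }m.\label{eq:return}
\end{equation}

\subsection{A multiplicity estimate}

We now show that a relation cannot be deformed, together with its curve, to high order.

\begin{prop}
\label{prop:mult}There is an integer $\ell\ge1$ for which the following data do not exist: a local configuration $(Y,u,g)$, an integer $q\ge1$, and vectors $y(z,\tau)\in\C^{s}$ and $c(z,\tau)$, polynomial in $\tau$ with coefficients holomorphic on $Y$, such that $y_{1}=0$, $y$ has order exactly $q$ in $\tau$, $c(\cdot,0)\ne0$, and for $z$ near $u$
\[
c(z,\tau)\cdot\Phi\bigl(g(z)+y(z,\tau)\bigr)=O(\tau^{\ell q}).
\]
\end{prop}

\begin{proof}
Suppose that such data exist for every $\ell$, and fix $\ell$ for the moment. The vector $c(\cdot,0)$ is a relation, and the displayed identity holds on all of $V$. Write $y=\tau^{q}(y^{0}(z)+O(\tau))$ and choose a typical $x$ with $c(x,0)\ne0$ and $y^{0}(x)\ne0$. Put $\alpha_{i}=y_{i}^{0}(x)/g_{i}'(x)$. Then $\alpha_{1}=0$, and after rescaling $\tau$ we have $\max|\alpha_{i}|=1$.

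Substitute $z=x+2^{-m}w$ and $\tau=2^{-m/q}\sigma$. For $|w|,|\sigma|\le1$ we have, as $m\to\infty$,
\[
g_{i}(z)+y_{i}(z,\tau)=g_{i}\bigl(x+2^{-m}(w+\alpha_{i}\sigma^{q}+o(1))\bigr).
\]
So Lemma \ref{lem:doubling} applies to the basic cocycle, with $v=c$ and $\xi=g+y$. Let $T\to\infty$. Along a subsequence of the resulting integers $m$, the pairs $(g^{[m]},u_{m})$ converge to some $(h,u')\in\KK$, and the vectors $v^{[m]}/\|v^{[m]}\|_{m}$ converge on the open unit bidisc to some $\tilde{c}(w,\sigma)$. Write $h(w+\alpha t)$ for $(h_{i}(w+\alpha_{i}t))_{i}$. By (\ref{eq:transport}),
\[
\tilde{c}(w,\sigma)\cdot\Phi\bigl(h(w+\alpha\sigma^{q})\bigr)=O(\sigma^{\ell q})\qquad(w\in B(u',\kappa)).
\]
Write $\tilde{c}=\sum_{0\le a<q}\sigma^{a}c_{a}(w,\sigma^{q})$. By Parseval's formula, the mean squares of the $c_{a}(w,t)$ add up to at most 1 at radius 1, and to at least $\beta_{0}^{2}$ at radius $1/2$. So a constant multiple of some $c_{a}$ lies in $\mathcal{B}_{\beta_{0}}$. Separating the powers of $\sigma$ modulo $q$, we see that
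\[
c_{a}(w,t)\cdot\Phi\bigl(h(w+\alpha t)\bigr)=O(t^{\ell}).
\]

The triples consisting of $(h,u')$, $\alpha$ and the normalized $c_{a}$ lie in a compact set which does not depend on $\ell$. Letting $\ell\to\infty$, we obtain $(h,u)\in\KK$, a vector $\alpha$ with $\alpha_{1}=0$ and $\max|\alpha_{i}|=1$, and a non-zero holomorphic $c(w,t)$ on the unit bidisc, such that $c(w,t)\cdot\Phi(h(w+\alpha t))=0$ near $(u,0)$.

For all small $t$ outside a discrete set, $c(\cdot,t)$ is thus a relation on the configuration $w\mapsto h(w+\alpha t)$ on $D_{1}$. By Lemma \ref{lem:aligned}, the distance from $u$ to the boundary of the corresponding domain $V$ is $\dist(u+\alpha_{i}t,h_{i}^{-1}(\partial\Omega_{i}))$, for every $i$. Taking $i=1$ shows that it is independent of $t$. Taking $i$ with $\alpha_{i}\ne0$, we conclude that the distance to the non-empty closed set $h_{i}^{-1}(\partial\Omega_{i})$ is a positive constant near $u$. This is absurd, since it decreases as we move towards a nearest point.
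\end{proof}

\subsection{A proposition on nearby curves}

Call $(h,u)\in\KK$ \emph{non-isolated} if there are holomorphic maps $y^{j}:D_{3/4}\to\C^{s}$ and holomorphic row vectors $c^{j}$ on $D_{3/4}$ such that
\[
y_{1}^{j}=0,\qquad y^{j}\ne0,\qquad y^{j}\to0,\qquad c^{j}\to c^{0}\ne0,\qquad c^{j}\cdot\Phi(h+y^{j})=0\text{ near }u,
\]
the convergence being uniform. This notion arises as follows. Suppose that $h^{j}\to h$ on $D_{1}$, and that the $h^{j}$ carry relations, valid on a fixed neighbourhood of $u$, which converge on $D_{1}$ to a non-zero vector. The maps $\varphi_{j}=(h_{1}^{j})^{-1}\circ h_{1}$ tend to the identity on $D_{3/4}$. Taking $y^{j}=h^{j}\circ\varphi_{j}-h$, we see that
\begin{equation}
\text{either }h^{j}\circ\varphi_{j}=h\text{ for all large }j,\text{ or }(h,u)\text{ is non-isolated.}\label{eq:either}
\end{equation}

\begin{prop}
\label{prop:isolated}No element of $\KK$ is non-isolated.
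\end{prop}

\begin{proof}
Fix $\ell$ as in Proposition \ref{prop:mult}, and let
\[
J=\bigotimes_{i}\bigl(F_{i}^{(a)}(x_{i})/a!\bigr)_{0\le a\le\ell}.
\]
Differentiating (\ref{eq:system}) gives a block triangular system for each factor, with diagonal blocks $(R_{i}')^{a}A_{i}$. So $J$ satisfies (\ref{eq:transport}) for a cocycle, which we call the \emph{jet cocycle}. For $y\in\C^{s}$ and a row vector $c$, let $\Theta(y,c)$ be the row vector with blocks $y_{1}^{a_{1}}\cdots y_{s}^{a_{s}}c$, $0\le a_{i}\le\ell$. Taylor's formula reads
\begin{equation}
c\cdot\Phi(p+y)=\Theta(y,c)\cdot J(p)+O(|y|^{\ell+1}).\label{eq:taylor}
\end{equation}
Let $\FF$ be the field of meromorphic functions on $D$. For $(h,u)\in\KK$ let $r(h,u)$ be the dimension of the space of row vectors over $\FF$ which annihilate $J(h)$ near $u$.

Suppose that non-isolated pairs exist, and choose one for which $r=r(h,u)$ is maximal. We shall find another with a larger value of $r$. Work on $D$. By Lemma \ref{lem:aligned}, the configurations $h$ and $h+y^{j}$, for large $j$, have the same domain $V$, namely the component of $h_{1}^{-1}(\Omega_{1})$ containing $u$. Let $\Pi$ be the exterior product of a holomorphic basis of the space defining $r$, and put
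\[
Q(y,c)=\Theta(y,c)\wedge\Pi.
\]
This is a vector of polynomials in $(y,c)$ with coefficients holomorphic on $D$. On $V$,
\begin{equation}
\text{the contraction of }Q(y,c)\text{ with }J(h)\text{ is }\bigl(\Theta(y,c)\cdot J(h)\bigr)\,\Pi.\label{eq:contract}
\end{equation}

\medskip{}

\emph{Step 1: a lower bound for $Q$.} For $2\le i\le s$ let $W_{i}$ be the Zariski closure of the graph of $(y,c)\mapsto y_{i}^{-\ell}Q(y,c)$ on $\{y_{1}=0,\ y_{i}\ne0\}$. It is a geometrically irreducible affine variety over $\FF$. We claim that it does not contain the point $(0,c^{0},0)$.

If it does, there is a curve in $W_{i}$, over the algebraic closure $\overline{\FF}$, which passes through this point and is not contained in $\{y_{i}=0\}$. A formal branch of the curve gives power series $y(\tau),c(\tau)$ over $\overline{\FF}$ with $y_{1}=0$ and $c(0)=c^{0}$, such that $y$ has finite order $q\ge1$ and $Q(y(\tau),c(\tau))=O(\tau^{\ell q})$. Truncate them after the term in $\tau^{\ell q}$. The coefficients lie in a finite extension of $\FF$, so they can be realized as holomorphic functions on a small disc centered at a suitable point of $\partial V$. On this disc (\ref{eq:contract}) and (\ref{eq:taylor}) give $c(\tau)\cdot\Phi(h+y(\tau))=O(\tau^{\ell q})$ at the points of $V$. This contradicts Proposition \ref{prop:mult}, and proves the claim.

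So there are polynomials $p_{i}$, with coefficients holomorphic on $D$, such that $p_{i}(y,c,y_{i}^{-\ell}Q(y,c))=0$ identically on $\{y_{1}=0\}$, while $p_{i}(0,c^{0},0)\ne0$. Put $Q^{j}=Q(y^{j},c^{j})$. Let $x\in D$ be a point at which none of the functions $p_{i}(0,c^{0},0)$ vanishes. Near $x$, and for large $j$, the vector $(y_{i}^{j})^{-\ell}Q^{j}$ cannot be small. Hence there is a $\kappa'>0$ such that
\begin{equation}
|Q^{j}(z)|\ge\kappa'|y^{j}(z)|^{\ell}\qquad(z\text{ near }x,\ j\text{ large}).\label{eq:lower}
\end{equation}

\medskip{}

\emph{Step 2: the choice of a point and a scale.} Let $e^{-L_{j}}=\max_{\overline{D}}|y^{j}|$, so that $L_{j}\to\infty$. The functions $L_{j}^{-1}\log|y^{j}|$ are subharmonic and negative on $D_{3/4}$, with maximum $-1$ on $\overline{D}$. By Hartogs' lemma their upper limit is not identically $-\infty$. By the Brelot--Cartan theorem it is therefore finite outside a polar set. Choose $x$ typical for $h$, outside this set, such that (\ref{eq:lower}) holds and $c^{0}(x)\ne0$. Along a subsequence, $|Q^{j}(x)|\ge e^{-CL_{j}}$ for a constant $C$. The $Q^{j}$ are uniformly bounded near $x$.

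Let $T_{j}=\lfloor\theta L_{j}\rfloor$, where $\theta>0$ is a small constant, fixed below. Apply Lemma \ref{lem:doubling}, with $T=T_{j}$, to three vectors:
\begin{itemize}
\item $c^{0}$, with $\xi=h$ and the basic cocycle;
\item $c^{j}$, with $\xi=h+y^{j}$ and the basic cocycle;
\item $Q^{j}$, with $\xi=h$ and the $(r+1)$-st exterior power of the jet cocycle.
\end{itemize}
The condition on $h+y^{j}$ holds if $\theta<1/3$, for then $2^{3T_{j}}e^{-L_{j}}\to0$. The bound in the lemma is independent of $j$. We obtain good integers $m=m_{j}<2T_{j}$ such that the three transported vectors, normalized and written in the variable $w=2^{m}(z-x)$, lie in one set $\mathcal{B}_{\beta}$. Passing to a subsequence, we may assume that they converge to non-zero limits, and that $(h^{[m]},u_{m})\to(h',u')\in\KK$. Let $Q'$ be the limit of the third vector.

The pair $(h',u')$ is non-isolated. Indeed, the maps $h^{[m]}$ and $R^{\bn(m)}((h+y^{j})(x+2^{-m}w))$ both tend to $h'$, and carry relations on $B(u_{m},\kappa)$ with non-zero limits. They have the same first coordinate. They are distinct, because $R^{\bn(m)}$ is injective on $P_{m}$. So the first alternative in (\ref{eq:either}) cannot hold for both sequences.

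\medskip{}

\emph{Step 3: the rank increases.} Choose a closed disc $D'\subset B(u',\kappa)$ on which no $F_{i}\circ h_{i}'$ has a pole. (In this proof $h'$ is a map, not a derivative.) Let $w\in D'$ and $z=x+2^{-m}w$, which lies in $V$. Below, $C_{3}$ denotes constants independent of $j$ and $\theta$, and $j$ is large.

By (\ref{eq:transport}) and (\ref{eq:cocycle}), $\Phi$ is holomorphic and bounded by $e^{C_{3}T_{j}}$ on a polydisc around $h(z)$ whose radius is a fixed multiple of $2^{-m}$. Since $c^{j}(z)\cdot\Phi(h(z)+y^{j}(z))=0$, Cauchy's estimate for the remainder in (\ref{eq:taylor}) gives
\[
\bigl|\Theta(y^{j},c^{j})\cdot J(h)\bigr|(z)\le e^{C_{3}T_{j}}|y^{j}(z)|^{\ell+1}.
\]
Let $\widetilde{Q}^{j}$ be the transported vector, before normalization. Its contraction with $J(h^{[m]})$ is the transport of the $r$-vector in (\ref{eq:contract}). So this contraction has size at most $e^{C_{3}T_{j}}|y^{j}(z)|^{\ell+1}$ at $w$. On the other hand $|Q^{j}(z)|\le2\|Q^{j}\|_{m}$, because $|w|\le1/2$. So (\ref{eq:cocycle}) and (\ref{eq:lower}) give
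\[
\|\widetilde{Q}^{j}\|_{m}\ge e^{-C_{3}T_{j}}|y^{j}(z)|^{\ell}.
\]
After normalization, the contraction is therefore at most $e^{2C_{3}T_{j}-L_{j}}$ on $D'$. If $2C_{3}\theta<1$ this tends to zero.

Thus $Q'$ is a non-zero holomorphic $(r+1)$-vector whose contraction with $J(h')$ vanishes on $B(u',\kappa)$. Its contractions with $r$ constant vectors are holomorphic row vectors annihilating $J(h')$. They span a space of dimension at least $r+1$ over $\FF$, since $Q'$ lies in the $(r+1)$-st exterior power of that space. So $r(h',u')>r$, contrary to the choice of $(h,u)$.
\end{proof}

\subsection{An algebraicity lemma}

\begin{lem}
\label{lem:alg}Let $X=(\PP^{1})^{s}\times\PP^{N}$, with $N\ge0$, and let $\mathcal{T}(x,p)=(R^{\bn}(x),p\,U(x_{1}))$, where all $n_{i}\ge1$ and $U\in GL_{N+1}(\C(z))$. Let $\phi:D\to X$ be holomorphic, with univalent first coordinate. Suppose that $\psi_{1},\psi_{2}:D\to D$ are univalent, have disjoint relatively compact images, and satisfy $\mathcal{T}\circ\phi\circ\psi_{k}=\phi$ for $k=1,2$. Then $\phi(D)$ lies in an algebraic curve.
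\end{lem}

\begin{proof}
The Koenigs coordinate of $\psi_{1}$ identifies $D$ with a domain in $\C$ on which $\psi_{1}(\zeta)=\zeta/\lambda$, where $|\lambda|>1$. The equation $\phi(\lambda\zeta)=\mathcal{T}\phi(\zeta)$ extends $\phi$ holomorphically to $\C$. Let $Z$ be the Riemann surface whose points are the irreducible germs of curves in $X$ traced by $\phi$. Then $\phi$ factors through a holomorphic surjection $\C\to Z$, so $Z$ is compact or isomorphic to $\C$ or $\C^{\times}$. If $Z$ is compact, we are done by Chow's theorem.

Otherwise consider the holomorphic self-map $f$ of $Z$ induced by $\mathcal{T}$. Its fibers have at most $\deg R^{\bn}$ points. It is not injective, because the germs at $\psi_{1}(w)$ and $\psi_{2}(w)$ are distinct and have the same image. So $f$ is a polynomial on $\C$, or a monomial on $\C^{\times}$, of degree at least 2. Replace $\mathcal{T}$ by $\mathcal{T}^{2}$, which has the same form. Each puncture of $Z$ then has a coordinate $w$, with $|w|$ large, in which $f(w)=w^{k}$ with $k\ge2$. It is enough to show that the map $Z\to X$ extends across the puncture.

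Consider first the coordinate $x_{i}=\pi(w)$. It satisfies $\pi(w^{k})=S(\pi(w))$, where $S$ is an iterate of $R_{i}$. We may assume that $\pi$ is non-constant. Put $\varphi(\zeta)=\pi(e^{\zeta})$ on a right half plane. Then $S^{n}\circ\varphi$ is invariant under translation by $2\pi\sqrt{-1}/k^{n}$. These translations, for all $n$, generate a dense group of vertical translations. Let $\mathcal{A}$ be the full basin of the attracting fixed point. The open set $\varphi^{-1}(\mathcal{A})$ is invariant under this group, so it is a union of vertical strips.

If the multiplier is non-zero, the composite of $\varphi$ with the Koenigs function of $\mathcal{A}$ is invariant under the same group, hence locally constant. So $\varphi^{-1}(\mathcal{A})$ is empty. If the multiplier is zero, let $\mathfrak{g}$ be the dynamical Green function of $\mathcal{A}$. It is positive, harmonic apart from isolated logarithmic poles, tends to 0 on $\partial\mathcal{A}$, and $\mathfrak{g}\circ S$ is a constant multiple of $\mathfrak{g}$. So $\mathfrak{g}\circ\varphi$ depends only on $\mathrm{Re}\,\zeta$, and is an affine function on each strip. It cannot vanish on both sides of a strip. Therefore some right half plane is contained in $\varphi^{-1}(\mathcal{A})$ or is disjoint from it. In all cases $\pi$ omits, near the puncture, either $\mathcal{A}$ or the Julia set. By Picard's theorem it extends meromorphically.

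Now lift the last coordinate to a holomorphic vector $p(w)$ without zeros, for $|w|$ large. Then $p(w^{k})=e(w)\,p(w)\,U(x_{1}(w))$, where $e$ is holomorphic without zeros for $|w|$ large, and $U(x_{1}(w))$ grows at most polynomially. Let $I(t)$ be the mean of $\log|p|$ on $|w|=e^{t}$. The mean of $\log|e(w)|$ is affine in $t$. So $I(kt)\le I(t)+Ct$, which implies $I(t)\le C't$. By Jensen's formula, a linear form in $p$ which does not vanish identically has finitely many zeros near the puncture. By Picard's theorem again, the ratios of the coordinates of $p$ extend meromorphically.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:isolated}, (\ref{eq:either}) and the compactness of $\mathcal{B}_{\beta_{0}}$, every $(h,u)\in\mathcal{X}$ has a neighbourhood in $\mathcal{X}$ whose members $(\tilde{h},\tilde{u})$ satisfy $\tilde{h}\circ\varphi=h$ on $D$. Here $\varphi$ is univalent and close to the identity, and $\varphi(u)\in B(\tilde{u},\kappa)$. Cover $\mathcal{X}$ by finitely many such neighbourhoods, with centers $(h^{a},u_{a})$. Let $V_{a}\subset D$ be the domain of the configuration $(D,u_{a},h^{a})$.

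Let $(Y,u,g)$ be a local configuration with a holomorphic relation $c$, and $x$ a typical point with $c(x)\ne0$. By (\ref{eq:return}) there are an index $a$, a vector $\bn$ of positive integers, and a univalent $\psi:D\to Y$, with image as close to $x$ as we please, such that
\begin{equation}
R^{\bn}\circ g\circ\psi=h^{a},\qquad\psi(V_{a})\subset V.\label{eq:edge}
\end{equation}
For the inclusion, note that $\psi(u_{a})\in V$, and that $g_{1}\psi(V_{a})$ is a connected subset of the full basin of $R_{1}$. So it lies in $\Omega_{1}$, and Lemma \ref{lem:aligned} applies.

Apply this to each $h^{a}$ at two different typical points. We obtain a finite directed graph on the indices $a$. Two edges leave every vertex, and the maps $\psi$ attached to them have disjoint relatively compact images. From any vertex we can reach a strongly connected component which no edge leaves. At a vertex of this component, both outgoing edges can be completed to loops. Composing the two loops in the two possible orders, we obtain a configuration $(D,u_{a},h)$, where $h=h^{a}$, and univalent maps $\psi_{1},\psi_{2}:D\to D$ with disjoint relatively compact images, such that for a single $\bn$
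\begin{equation}
R^{\bn}\circ h\circ\psi_{k}=h,\qquad\psi_{k}(V_{a})\subset V_{a}\qquad(k=1,2).\label{eq:loops}
\end{equation}
Moreover, given any configuration $(Y,u,g)$ with a relation, we can choose $h$ so that $R^{\bn_{0}}\circ g\circ\psi_{0}=h$ for some $\bn_{0}$ and some univalent $\psi_{0}:D\to Y$.

Suppose that $s=1$. Let $\mathcal{N}\ne0$ be the space of row vectors over $\FF$ which annihilate $F(h)$ on $V_{a}$, and let $r$ be its dimension. Put $A_{n}(z)=A(z)A(Rz)\cdots A(R^{n-1}z)$. By (\ref{eq:loops}), the map $c\mapsto(c\circ\psi_{k})\,A_{n}(h\circ\psi_{k})$ sends a basis of $\mathcal{N}$ to a basis of $\mathcal{N}$. So Lemma \ref{lem:alg} applies to $\phi=(h,p)$, where $p$ is the Pl\"ucker point of $\mathcal{N}$ and $U=\bigwedge^{r}A_{n}$. It follows that $p$ is an algebraic function of $z=h(w)$. Then $\mathcal{N}$ contains a non-zero vector of algebraic functions of $z$, contrary to the hypothesis on $F$. Hence $s\ge2$.

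Now apply Lemma \ref{lem:alg} with $N=0$. It shows that $h(D)$ lies in an irreducible algebraic curve $\mathcal{C}$, and $R^{\bn}(\mathcal{C})=\mathcal{C}$ by (\ref{eq:loops}). All the coordinates are non-constant on $\mathcal{C}$, so projecting to two of them shows that the corresponding maps are intertwined. Finally, $g(Y)$ lies in an irreducible curve $\mathcal{C}_{0}$ with $R^{\bn_{0}}(\mathcal{C}_{0})=\mathcal{C}$. For large $j$ the curve $R^{j\bn}(\mathcal{C}_{0})=R^{j\bn-\bn_{0}}(\mathcal{C})$ does not depend on $j$. So $\mathcal{C}_{0}$ is preperiodic under $R^{\bn}$, and Theorem \ref{thm:main} is proved.

\section{The theorems on algebraic independence}

Theorem \ref{thm:many} is now immediate. Take for $Y$ the compact Riemann surface of the algebraic functions $t,g_{1},\dots,g_{s}$, and apply Theorem \ref{thm:main} to the vectors $F_{i}=(1,f_{i},\dots,f_{i}^{N})$, for every $N$.

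For Theorem \ref{thm:pair} we have to make the preperiodicity of the diagonal explicit.

\begin{lem}
\label{lem:diagonal}Let $R$ and $S$ have an attracting fixed point at $0$. If the diagonal of $\PP^{1}\times\PP^{1}$ is preperiodic under some $(R^{a},S^{b})$, then $R^{a'}\circ S^{b'}=R^{2a'}$ for some $a',b'\ge1$.
\end{lem}

\begin{proof}
Replacing $R$ and $S$ by iterates, we may assume that the image of the diagonal under $(R^{n},S^{n})$ is the same curve for all $n\ge1$. The germ $t\mapsto(R^{n}(t),S^{n}(t))$ traces one of its finitely many branches at the origin, and $(R,S)$ sends the $n$-th branch to the next. Passing to iterates once more, we may assume that the branch does not depend on $n$. Comparing the orders of the two coordinates, we see that $R$ and $S$ have the same local degree $k$ at $0$.

If $k=1$, the branch is the graph of $S\circ R^{-1}$ and also of $S^{2}\circ R^{-2}$. Hence $R=S$.

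If $k\ge2$, let $t$ be a B\"ottcher coordinate for $R$ and $\theta(t)=\theta_{1}t+\cdots$ one for $S$. In these coordinates the branch is $(x,y)=(t^{k^{n}},\theta(t)^{k^{n}})$. Thus $y/x$ tends to $\theta_{1}^{k^{n}}$, and so $\theta_{1}^{k}=\theta_{1}^{k^{2}}$. If the first non-linear term of $\theta$ had degree $j+1$, then $y/x-\theta_{1}^{k^{n}}$ would have order $j/k^{n}$ in $x$, which depends on $n$. So $\theta$ is linear. In the coordinate $t$ we now have $R(t)=t^{k}$ and $S(t)=\theta_{1}^{k-1}t^{k}$. Therefore $R\circ S(t)=t^{k^{2}}=R^{2}(t)$.
\end{proof}

We turn to the proof of Theorem \ref{thm:pair}. Suppose that (iv) fails. There are then $K$-linearly independent families in $\M_{R}$ and in $\M_{S}$ whose products satisfy a non-trivial linear relation over $K$. Let $Y$ be a compact Riemann surface on which $z$ and the coefficients of the relation are meromorphic, and take $g=(z,z)$. By Theorem \ref{thm:main} the diagonal is preperiodic, and by Lemma \ref{lem:diagonal} condition (i) fails. Thus (i) implies (iv). Clearly (iv) implies (iii), and (iii) implies (ii).

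If (i) fails, take $r(z)=z/(z-w)$ in (\ref{eq:example}), where $w\ne0,\infty$ lies in the immediate basin $\Omega$ of $R$. The series defines a meromorphic function $f$ on $\Omega$. It is $R$-Mahler, by means of the vector $(1,f,f\circ R,\dots,f\circ R^{a-1})$, and likewise $S$-Mahler. Since $w$ is not periodic, $f$ has a pole at each of the infinitely many points $z\in\Omega$ with $R^{an}(z)=w$ for some $n\ge1$. So $f$ is transcendental and (ii) fails. This completes the proof.

\bigskip{}

When $R'(0)=0$, as in the classical case, our results apply to formal Laurent series, because every formal solution of (\ref{eq:system}) converges. Indeed, write $F=P+z^{\nu}H$, where $P$ is a vector of Laurent polynomials and $H$ a vector of power series. Then $H=B+z^{-\nu}R^{\nu}A\cdot(H\circ R)$, where $B$ is rational and $R^{\nu}$ denotes here the $\nu$-th power. For large $\nu$ the matrix $z^{-\nu}R^{\nu}A$ vanishes at $0$, and so $B$ has no pole there. Iterating the equation gives a series for $H$ which converges both formally and uniformly near $0$.

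\section{Repelling analogues}

The definition of $\M_{S}$ makes sense for any non-constant rational map $S$ fixing $0$. If the fixed point is repelling, Theorem \ref{thm:pair} holds with no exception.

\begin{prop}
\label{prop:repelling}Let $R$ have degree at least 2 and an attracting fixed point at $0$. Let $S$ be a rational map, possibly of degree 1, with $S(0)=0$ and $|S'(0)|>1$. Then $K\M_{R}$ and $K\M_{S}$ are linearly disjoint over $K$.
\end{prop}

\begin{proof}
Let $\mu=S'(0)$, and let $\Psi:\C\to\PP^{1}$ be the Poincar\'e function, so that $\Psi(\mu\zeta)=S(\Psi(\zeta))$, $\Psi(0)=0$ and $\Psi'(0)=1$. If $f\in\M_{S}$, the functional equation extends $f\circ\Psi$ meromorphically to $\C$. So finitely many given elements of $K\M_{S}$ become meromorphic on a finite branched cover $Y$ of $\C$. By Picard's theorem, the image of $\Psi$ is not contained in the basin of $R$. By Theorem \ref{thm:main} with $s=1$, elements of $\M_{R}$ which are linearly independent over $K$ remain so over the meromorphic functions on $Y$.
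\end{proof}

This covers linear $q$-difference equations with $|q|\ne1$. It also covers Latt\`es maps, which are the quotients of the maps $z\mapsto pz$ on elliptic curves considered in \cite{dS1,dS2}. Two natural cases remain.

\bigskip{}

\textbf{Question: }Suppose that $0$ is repelling for both $R$ and $S$, that these maps have no common iterate, and that they are not both quotients of affine maps of one-dimensional algebraic groups. Are $K\M_{R}$ and $K\M_{S}$ linearly disjoint over $K$? In the attracting case, does condition (i) for every pair among $R_{1},\dots,R_{s}$ imply that the $s$ algebras $K\M_{R_{i}}$ are linearly disjoint?

\bigskip{}

Our method answers neither part. In the first there is no basin, and no natural boundary to magnify. In the second, when $s\ge3$ and some of the maps are intertwined, the magnified curves may approach a curve on which a proper subfamily satisfies a relation, so that (\ref{eq:M}) is no longer available.

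\end{document}
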